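# Dirac Operators along Almost Harmonic Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Łojasiewicz–Simon inequality with exponent $\alpha>1$ for all maps of bounded energy from $S^2$ to a closed locally symmetric space. No assumption is made on bubbling. Consequently the harmonic map flow of such maps converges at a polynomial rate. The proof expresses the energy through the spectrum of a pencil of Dirac operators along the map.

## 1. Introduction

This paper asks whether the Łojasiewicz–Simon inequality for the Dirichlet energy survives bubbling. Simon [Si] showed that a map $u$ which is $C^{2,\gamma}$-close to a harmonic map of energy $E_0$ into an analytic target satisfies
$$|E(u)-E_0|\le C\|\tau(u)\|_{L^2}^{\alpha}\qquad\text{for some }\alpha>1. \tag{1.1}$$
The condition $\alpha>1$ is what gives trajectories of the gradient flow finite length and a polynomial rate of convergence. On a surface, however, a map with small tension is in general only close to a bubble tree, and Simon's argument does not apply.

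Most is known for maps from $S^2$ to itself. Topping [T1, T2] obtained (1.1) with $\alpha=2$ under hypotheses on the bubble tree. Waldron [W1] proved it with $\alpha=1$ in general, and with $\alpha>1$ unless $u$ is nearly constant on an open set. These proofs split the energy into a holomorphic and an antiholomorphic part. For analytic targets, Rupflin [R1, R2] treated certain configurations with a single bubble, following work of Malchiodi–Rupflin–Sharp [MRS] on the $H$-functional. Weighted inequalities for finite-time singularities appear in [W2] for the target $S^2$ and in [RWW] for isolated bubbles. These results leave (1.1) open near general bubble trees in $S^n$, $\mathbb{CP}^n$, Grassmannians and Lie groups. For such targets harmonic spheres need not be $\pm$holomorphic, and already in $S^4$ they can carry non-integrable Jacobi fields [LW].

We prove (1.1) for all these targets and all bubble trees, when the domain is $S^2$. The starting point is the idea of Chen–Jost–Li–Wang [CJLW] to study a map together with the conformally covariant Dirac operator along it. As there, the tools are a Weitzenböck formula and a quadratic differential. We use the operator as a measuring device: the points at which a pencil of such operators acquires harmonic spinors record how far the energy is from being quantized.

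Here is the setting. For a smooth map $u:S^2\to N$ let $E(u)=\frac12\int|du|^2$, and let $\tau(u)$ be the tension field. Let $\mathcal E(N)$ be the set of finite sums of energies of harmonic maps $S^2\to N$. Our main result (Theorem 4.3) says that for every closed locally symmetric $N$ and every $\Lambda$ there are $C$ and $\alpha>1$ with
$$\operatorname{dist}\big(E(u),\mathcal E(N)\big)\le C\|\tau(u)\|_{L^2}^{\alpha}\qquad\text{whenever }E(u)\le\Lambda. \tag{1.2}$$

The essential case is $N=U(m)$. There the pencil comes from the loop of connections in Uhlenbeck's theory of harmonic maps [U], and (1.2) is a quantitative form of Valli's theorem [V] that $\mathcal E(U(m))\subset 8\pi\mathbb Z$. We also borrow Segal's Grassmannian model [Se]. The use of spectral points is suggested by Atiyah's correspondence between instantons and loop groups [A], and our trace formula is of the type computed by Quillen [Q]. Arguing along a semialgebraic curve is classical (cf. [K]), and the vector field in Section 4 is modelled on Lipschitz stratifications [M].

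In Section 2 we express the energy defect through the spectral points. In Section 3 we realize these points in a finite-dimensional semialgebraic family and compute their first variation. In Section 4 we prove (1.2) and the polynomial convergence of the flow (Theorem 4.4).

## 2. The Dirac operators along a map

Give $U(m)$ the metric $|X|^2=\operatorname{tr}XX^*$. In this section $g:S^2\to U(m)$ is smooth, $E(g)\le\Lambda$, and
$$\delta:=\|\tau(g)\|_2\le\delta_0 .$$
The small constant $\delta_0$ and the constants $C$ depend only on $m$ and $\Lambda$.

Let $z$ be a stereographic coordinate. Coefficients such as $A_z$ stand for the corresponding forms, and their norms are taken in the round metric. Integrals of the trace of a $(1,0)$-coefficient times a $(0,1)$-coefficient are taken against $d^2x$ and are conformally invariant.

Write $\frac12g^{-1}dg=A_zdz+A_{\bar z}d\bar z$ and
$$\nabla^\lambda=d+(1-\lambda^{-1})A_z\,dz+(1-\lambda)A_{\bar z}\,d\bar z .$$
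For $\lambda=e^{i\theta}$ this is a unitary connection on the trivial bundle $\mathbb C^m$. The Maurer–Cartan equation $\partial_{\bar z}A_z-\partial_zA_{\bar z}=2[A_z,A_{\bar z}]$ gives its curvature:
$$F^\lambda=-\tfrac12\sin\theta\;g^{-1}\tau(g)\,d\mathrm{vol}. \tag{2.1}$$

Let $K$ be the canonical bundle and $S=K^{1/2}$ the half-spinor bundle. The *Dirac operators along $g$* are
$$D_\lambda=\bar\partial+(1-\lambda)A_{\bar z}\,d\bar z\quad\text{on }S\otimes\mathbb C^m,\qquad\lambda\in\mathbb C .$$
They have index zero. In the adjoint representation, $D_0$ is a chiral half of the operator of [CJLW]. Fix a point $z_0\in S^2$.

**Lemma 2.1.** *For $\lambda$ near the unit circle there is a unique $\Psi(\lambda,\cdot):S^2\to GL_m(\mathbb C)$ with*
$$\Psi^{-1}\Psi_{\bar z}=(1-\lambda)A_{\bar z},\qquad\Psi(\lambda,z_0)=I,$$
*and it is holomorphic in $\lambda$. Put*
$$\beta=\Psi^{-1}\Psi_z-(1-\lambda^{-1})A_z,\qquad H=(\Psi\Psi^*)^{-1}.$$
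*Then $\beta=0$ for $\lambda=\pm1$, and for $|\lambda|=1$*
$$\|H-I\|_\infty+\|dH\|_4+\|\beta\|_4+\|\beta_\theta\|_4\le C\delta. \tag{2.2}$$

*Proof.* Let $|\lambda|=1$, and let $\bar\partial^\lambda$ be the $(0,1)$-part of $\nabla^\lambda$. The bundles $S$ and $K$ have constant negative curvature. So for a section $\sigma$ of $S\otimes\mathbb C^m$ or $K\otimes\mathbb C^m$ the Weitzenböck formula gives
$$\|\nabla^\lambda\sigma\|_2^2+\|\sigma\|_2^2\le C\|\bar\partial^\lambda\sigma\|_2^2+C\|F^\lambda\|_2\|\sigma\|_4^2 .$$
By the inequalities of Kato and Sobolev the left side controls $\|\sigma\|_4^2$. For small $\delta_0$ we obtain from (2.1)
$$\|\sigma\|_4\le C\|\bar\partial^\lambda\sigma\|_2. \tag{2.3}$$
In particular $\ker D_\lambda=0$. By Grothendieck's splitting theorem, the degree zero bundle $(\mathbb C^m,\bar\partial^\lambda)$ is holomorphically trivial.

Thus $s\mapsto(\bar\partial^\lambda s,s(z_0))$ is an isomorphism in Hölder spaces. It remains one for nearby $\lambda$, and its inverse is holomorphic in $\lambda$. Let $s$ be the holomorphic frame with $s(z_0)=I$, and set $\Psi=s^{-1}$. For $\lambda=1$ and $\lambda=-1$ we get $\Psi=I$ and $\Psi=g(z_0)^{-1}g$ respectively, so $\beta=0$ there.

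We have $\nabla^\lambda s=-\beta s\,dz$ and $\bar\partial^\lambda\nabla^\lambda s=F^\lambda s$. Hence (2.3) gives $\|\beta s\|_4\le C\delta\|s\|_\infty$. Since $H=s^*s$, it follows that $\|dH\|_4\le C\delta\|H\|_\infty$. As $H(z_0)=I$, Morrey's inequality yields the first three bounds in (2.2). In particular $\Psi^{\pm1}$ is bounded.

Put $a=(1-\lambda)A_{\bar z}$. The connection $\nabla^\lambda+\beta\,dz$ is flat, so
$$(\beta_{\bar z}+[a,\beta])\,d\bar z\wedge dz=-F^\lambda .$$
Differentiating in $\theta$ and conjugating by $\Psi$, we find
$$\|\bar\partial(\Psi\beta_\theta\Psi^{-1}dz)\|_{4/3}\le C\big(\delta+\|A\|_2\|\beta\|_4\big)\le C\delta .$$
The operator $\bar\partial$ is injective on $K$, and $W^{1,4/3}\subset L^4$. This gives the last bound. ∎

We recall the theorem of Gohberg and Sigal [GS]. Let $D_\lambda$ be a holomorphic family of Fredholm operators near the closed unit disc, invertible on the circle.

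- It fails to be invertible at finitely many points $\lambda_1,\dots,\lambda_n$, listed with algebraic multiplicity. We call them the *spectral points*.
- They do not change, nor do their multiplicities, if $D_\lambda$ is multiplied by invertible holomorphic families.
- With $\chi(\lambda)=\prod_j(\lambda-\lambda_j)$, the family $\chi D_\lambda^{-1}$ is holomorphic.
- For $k\ge0$ the operator $T_k=\frac1{2\pi i}\oint\lambda^kD_\lambda^{-1}\partial_\lambda D_\lambda\,d\lambda$ has finite rank, and its trace is
$$p_k:=\sum_j\lambda_j^k .$$

**Lemma 2.2.** *Let $D_\lambda=\bar\partial+a\,d\bar z$ on $S\otimes\mathbb C^m$, with $a$ smooth and holomorphic in $\lambda$ near the closed disc. Suppose that near the circle $a=\Psi^{-1}\Psi_{\bar z}$, with $\Psi$ smooth, invertible and holomorphic in $\lambda$. Put $c=\Psi^{-1}\Psi_z$. Then*
$$p_k=-\frac1{2\pi^2 i}\oint\lambda^k\int_{S^2}\operatorname{tr}(a_\lambda c)\,d\lambda,\qquad k\ge0, \tag{2.4}$$
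*where $a_\lambda=\partial_\lambda a$. Moreover $\chi(\lambda)\Psi(\lambda,z)^{-1}\Psi(\lambda,w)$ extends holomorphically to the disc for all $z,w$.*

*Proof.* On the circle $D_\lambda=\Psi^{-1}\circ\bar\partial\circ\Psi$. So $D_\lambda$ is invertible there, and in any stereographic chart its inverse has the kernel
$$\frac{\Psi(z)^{-1}\Psi(w)}{\pi(z-w)}=\frac{I+(\bar w-\bar z)a(z)}{\pi(z-w)}-\frac{c(z)}\pi+O(|z-w|).$$
The first term on the right is holomorphic in $\lambda$ and does not contribute to $T_k$. Thus $T_k$ has finite rank and a continuous kernel. Integrating that kernel over the diagonal gives (2.4). The last assertion follows from $\oint\lambda^j\chi D_\lambda^{-1}d\lambda=0$ for all $j\ge0$. ∎

We return to the pencil along $g$.

**Proposition 2.3.** *The spectral points of $g$ satisfy $n\le C$, $|\lambda_j|\le\frac12$, and $|p_k|\le C\delta$ for $k\geq 1$. Moreover*
$$\Big|\frac{E(g)}{8\pi}-n-2\operatorname{Re}\sum_{k=1}^np_{2k}\Big|\le C\delta^{3/2}. \tag{2.5}$$

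*Proof.* **Step 1.** Put
$$e=\frac1\pi\int|A_z|^2=\frac{E(g)}{8\pi},\qquad b(\theta)=\frac\lambda\pi\int\operatorname{tr}(A_{\bar z}\beta)=\sum_{k\in\mathbb Z}b_k\lambda^k .$$
By Lemma 2.1, $|b|+|b'|\le C\delta$ and $b(0)=b(\pi)=0$. Since $a_\lambda=-A_{\bar z}$ and $A_{\bar z}=-A_z^*$,
$$-\frac\lambda\pi\int\operatorname{tr}(a_\lambda c)=e(1-\lambda)+b .$$
So (2.4) reads
$$n=e+b_0,\qquad p_k=b_{-k}\quad(k\ge1). \tag{2.6}$$
Hence $n\le C$ and $|p_k|\le C\delta$. By Newton's identities, all non-leading coefficients of $\chi$ are $O(\delta)$. Therefore $|\lambda_j|\le C\delta^{1/n}\le\frac12$, and $\sum_{k>2n}|p_k|\le C\delta^2$.

**Step 2.** We show that $|\operatorname{Im}b|\le C\delta^2$. Put $\xi=\Psi_\theta\Psi^{-1}$ and $\gamma=\Psi\beta\Psi^{-1}$. Then
$$\xi_{\bar z}=\Psi a_\theta\Psi^{-1},\qquad H_z=-H\gamma,\qquad H_\theta=-\xi^*H-H\xi. \tag{2.7}$$
Since $a_\theta=-i\lambda A_{\bar z}$, we have $\pi\operatorname{Im}b=\operatorname{Re}\int\operatorname{tr}(\xi_{\bar z}\gamma)$.

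Fix $\theta_0$, and let $\xi_0$ be the mean of $\xi$ at $\theta_0$. Replace $\Psi$ by $e^{-(\theta-\theta_0)\xi_0}\Psi$. This preserves $\beta$, the identities (2.7), and the value of $\Psi$ at $\theta_0$. We now work at $\theta_0$.

There $\xi$ has mean zero, so $\|\xi\|_{W^{1,2}}\le C$ by (2.7). Thus $\gamma_\theta=\Psi\beta_\theta\Psi^{-1}+[\xi,\gamma]$ is $O(\delta)$ in $L^2$, and so is $(H_\theta)_z=-H_\theta\gamma-H\gamma_\theta$. Now
$$\xi+\xi^*=-H_\theta-\xi^*(H-I)-(H-I)\xi .$$
This matrix is Hermitian, so (2.2) gives $\|d(\xi+\xi^*)\|_2\le C\delta$. Finally $\gamma=-H_z+O(\delta^2)$ in $L^2$. By Stokes' theorem,
$$2\pi\operatorname{Im}b=-\int\operatorname{tr}\big((\xi+\xi^*)_{\bar z}H_z\big)+O(\delta^2)=O(\delta^2).$$

**Step 3.** The function $\operatorname{Im}b$ is $O(\delta^2)$ and its derivative is $O(\delta)$. Splitting its Fourier series at $|k|=\delta^{-1}$ gives
$$\sum_k|b_k-\overline{b_{-k}}|\le C\delta^{3/2}.$$
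From $b(0)+b(\pi)=0$ we get $\sum_kb_{2k}=0$. So by (2.6),
$$e-n=-b_0=\sum_{k\ge1}(b_{2k}+b_{-2k})=2\operatorname{Re}\sum_{k\ge1}p_{2k}+O(\delta^{3/2}).$$
Together with Step 1 this proves (2.5). ∎

Proposition 2.3 already gives (1.2) for $U(m)$ with $\alpha=1$. To do better we must improve the bound on $p_k$ for $k\ge2$. We need the following estimate for the Hopf differential, which is due to Topping [T2] when the target is $S^2$.

**Lemma 2.4.** $\|\operatorname{tr}(A_z^2)\,dz^2\|_{4/3}\le C\delta$.

*Proof.* The Maurer–Cartan equation gives
$$\partial_{\bar z}\operatorname{tr}A_z^2=\operatorname{tr}\big(A_z(\partial_{\bar z}A_z+\partial_zA_{\bar z})\big).$$
The right side is bounded by $C|dg||\tau(g)|$, so it is $O(\delta)$ in $L^1$. There are no holomorphic quadratic differentials on $S^2$. Hence $\bar\partial$ on $K^2$ has a left inverse whose kernel is $O(\operatorname{dist}^{-1})$, and this maps $L^1$ to $L^{4/3}$. ∎

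## 3. Geometric aspects: an algebraic model

Let $H_+$ be the Hardy space of the disc with values in $\mathbb C^m$. For $\mu=(\mu_1,\dots,\mu_\ell)$ with $|\mu_j|\le\frac12$, put
$$B(\lambda)=\prod_{j=1}^\ell\frac{\lambda-\mu_j}{1-\bar\mu_j\lambda},\qquad e_j(\lambda)=\frac{\sqrt{1-|\mu_j|^2}}{1-\bar\mu_j\lambda}\prod_{i<j}\frac{\lambda-\mu_i}{1-\bar\mu_i\lambda}.$$
The functions $e_j$ are orthonormal and identify $H_+\ominus BH_+$ with $\mathbb C^{\ell m}$. Call a subspace $V\subset\mathbb C^{\ell m}$ *$\mu$-invariant* if $W=V\oplus BH_+$ is invariant under multiplication by $\lambda$.

In that case the Beurling–Lax theorem [L] gives $W=\Phi H_+$. Here $\Phi$ is a bounded holomorphic $m\times m$ matrix function on the disc, unitary on the circle, and unique up to a constant unitary factor on the right. Let $\Pi=(\Pi_{ij})$ be the orthogonal projection onto $V$, written in $m\times m$ blocks. Computing the reproducing kernel of $W$ in two ways gives
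$$\Phi(\lambda)\Phi(\nu)^*=B(\lambda)\overline{B(\nu)}\,I+(1-\lambda\bar\nu)\sum_{i,j}e_i(\lambda)\overline{e_j(\nu)}\,\Pi_{ij}.$$
So $\Phi$ is rational. Normalizing $\Phi(1)=I$, we get
$$\Phi(\lambda)=B(\lambda)\overline{B(1)}\,I+(1-\lambda)\sum_{i,j}e_i(\lambda)\overline{e_j(1)}\,\Pi_{ij}. \tag{3.1}$$
This expression is affine in $\Pi$ and smooth in $\mu$. Since $BH_+\subset\Phi H_+$, the matrix $\Phi(\lambda)$ is invertible in the disc except possibly at the $\mu_j$.

Fix integers $\ell,r$ and $d\ge1$. Let $\mathcal Y=\mathcal Y(\ell,r,d)$ be the set of pairs $\eta=(\mu,V)$, where $V:S^2\to Gr_r(\mathbb C^{\ell m})$ is holomorphic of degree $d$ and all its values are $\mu$-invariant. We represent $V$ by its Plücker vector $P=(P_I)$. This is a tuple of binary forms of degree $d$ without common zero, whose coefficient vector we normalize to length one. Then $\mathcal Y$ is a bounded semialgebraic set. It is in general not closed, and this is how bubbling appears in the model.

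For $\eta\in\mathcal Y$, formula (3.1) defines $\Phi(\lambda,z)$. Put
$$a=\Phi^{-1}\Phi_{\bar z},\qquad c=\Phi^{-1}\Phi_z .$$
Since $V$ is holomorphic, $\Phi_{\bar z}H_+\subset\Phi H_+$, so $a$ is holomorphic in the disc. On the circle $c=-a^*$, and we may write $c=\sum_{j\ge0}c_j\lambda^{-j}$. Define two functions on $S^2$:
$$\mathfrak a=\max_{|\lambda|=1}|c-c_0-c_1\lambda^{-1}|,\qquad\mathfrak q=|\operatorname{tr}c_1^2| .$$
They measure how far $\Phi$ is from being an extended solution in the sense of [U].

By (3.1), $a$ is a polynomial in $\lambda$ of bounded degree divided by $\prod(1-\bar\mu_j\lambda)$. On such functions the maximum norm and the $L^2$-norm on the circle are uniformly equivalent. Hence
$$\mathfrak a^2\le C\sum_{j\ge2}|c_j|^2. \tag{3.2}$$
Lemma 2.2 applies to $\bar\partial+a\,d\bar z$. We write $p_k(\eta)$ for the power sums of its spectral points.

**Proposition 3.1.** *Let $g$ be as in Section 2, with $n\ge1$. Then there is $\eta\in\mathcal Y(\ell,r,d)$, with $\ell,r,d\le C$, such that $p_k(\eta)=p_k$ for all $k$ and*
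$$\|\mathfrak a\|_4+\|\mathfrak q\|_{4/3}\le C\delta .$$

*Proof.* Let $\mu$ list each spectral point of $g$ twice, so that $BH_+=\chi^2H_+$. Since $\Psi(\lambda,z_0)=I$, Lemma 2.2 shows that $G=\chi\Psi$ and $\chi\Psi^{-1}$ are holomorphic in the disc. Therefore
$$BH_+\subset W(z):=G(\cdot,z)H_+\subset H_+ .$$
The spaces $V(z)=W(z)\ominus BH_+$ are $\mu$-invariant and depend smoothly on $z$. They depend holomorphically on $z$ because $G_{\bar z}=G(1-\lambda)A_{\bar z}$.

Let $\hat\beta(z)$ be the $L^2$-norm of $\beta(\cdot,z)$ on the circle. By (2.2), $\|\hat\beta\|_4\le C\delta$. The $z$-derivative of $V$ is induced by $w\mapsto\Psi_z\Psi^{-1}w$. On $H_+\ominus BH_+$ the maximum norm is controlled by the $L^2$-norm. Hence $|d\Pi|\le C(|A|+\hat\beta)$. So $V$ has bounded energy, and its degree $d$ is bounded.

Write $G=\Phi\Theta$. Then $\Theta H_+=H_+$, so $\Theta^{\pm1}$ is holomorphic near the closed disc. It is bounded by $C$ on the circle, and therefore on the disc. We have
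$$D_\lambda=\Theta^{-1}\circ(\bar\partial+a\,d\bar z)\circ\Theta,$$
so the two pencils have the same spectral points. In particular $d\ge1$, since otherwise $a=0$ and $n=0$.

Finally,
$$c=\Theta\big((1-\lambda^{-1})A_z+\beta\big)\Theta^{-1}-\Theta_z\Theta^{-1}.$$
Comparing Fourier coefficients gives
$$\sum_{j\ge2}|c_j|^2\le C\hat\beta^2,\qquad c_1=-\Theta(0)A_z\Theta(0)^{-1}+O(\hat\beta).$$
Thus $\mathfrak a\le C\hat\beta$ by (3.2), and $\mathfrak q\le|\operatorname{tr}A_z^2|+C(|A|+\hat\beta)\hat\beta$. Lemma 2.4 and Hölder's inequality finish the proof. ∎

From now until the end of Proposition 4.1, constants may depend on $\mathcal Y$ and $k$. We use standard facts of semialgebraic geometry [BCR]: the Tarski–Seidenberg theorem, finiteness of the number of components, semialgebraic choice, and Puiseux expansions of functions of one variable.

**Lemma 3.2.** *The functions $p_k$ are semialgebraic on $\mathcal Y$. There is a semialgebraic function $\mathfrak d$ on $\mathcal Y$ with*
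$$C^{-1}\big(\|\mathfrak a\|_3+\|\mathfrak q\|_{5/4}\big)\le\mathfrak d\le C\big(\|\mathfrak a\|_4+\|\mathfrak q\|_{4/3}\big). \tag{3.3}$$

*Proof.* If $\lambda$ is none of the $\mu_j$, then $\Phi(\lambda,\cdot)$ conjugates $\bar\partial+a\,d\bar z$ to $\bar\partial$. So the spectral points lie among the $\mu_j$. By (2.4), every $p_k$ is continuous on $\mathcal Y$.

Restrict to a subset of $\mathcal Y$ on which the pattern of coincidences among the $\mu_j$ is fixed. There the multiplicities are obtained from $p_0,\dots,p_{\ell-1}$ by inverting a Vandermonde matrix. They are continuous integers, hence constant on each of the finitely many components. This proves the first claim.

The functions $\mathfrak a$ and $\mathfrak q$ are semialgebraic in $(\eta,z)$. For $1\le p_0<p$, the weak norm
$$\sup_{t>0}\,t\,|\{|f|>t\}|^{1/p}$$
of a function on a bounded interval lies between $C^{-1}\|f\|_{p_0}$ and $\|f\|_p$. For rational $p$ it is semialgebraic on semialgebraic families. Indeed, in a semialgebraic family of subsets of the line, each member is a union of boundedly many intervals with semialgebraic endpoints.

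Cover $S^2$ by two coordinate squares, and on each take the weak norm in one variable and then in the other. Do this for $\mathfrak a$ with $(p_0,p)=(3,4)$ and for $\mathfrak q$ with $(p_0,p)=(\frac54,\frac43)$. The sum of the results is $\mathfrak d$. ∎

The next lemma shows that $p_k$ is critical wherever $\mathfrak a$ and $\mathfrak q$ vanish, provided $k\ge2$. It allows a simultaneous deformation of the domain, and $\mathfrak q$ controls the cost of that deformation.

**Lemma 3.3.** *Let $\eta(s)$ be a smooth curve in $\mathcal Y$ and let $k\ge2$. At a given $s$, let $X=v\,\partial_z+\bar v\,\partial_{\bar z}$ be a Lipschitz vector field supported in a fixed bounded region of $\mathbb C$, and put $Z=(\partial_s+X)\Phi$. Then*
$$\Big|\frac{dp_k}{ds}\Big|\le C\int_{S^2}\Big\{\mathfrak a\max_{|\lambda|=1}\big(|dZ|+|Z||d\Phi|+|\nabla X||d\Phi|\big)+\mathfrak q\,|\nabla X|\Big\}. \tag{3.4}$$

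*Proof.* Put $U=\Phi_\lambda\Phi^{-1}$ and $Y=\Phi_s\Phi^{-1}$. Then $\Phi a_s\Phi^{-1}=Y_{\bar z}$ and $\Phi c_s\Phi^{-1}=Y_z$, and likewise for $\lambda$ and $U$. By Stokes' theorem,
$$\partial_s\int\operatorname{tr}(a_\lambda c)-\partial_\lambda\int\operatorname{tr}(a_sc)=\int\operatorname{tr}(U_{\bar z}Y_z-Y_{\bar z}U_z)=0 .$$
Let $[f]_k$ denote the coefficient of $\lambda^{-k}$ in $f$. Differentiating (2.4) and integrating by parts in $\lambda$, we obtain
$$\frac{dp_k}{ds}=\frac k\pi\Big[\int\operatorname{tr}(a_sc)\Big]_k. \tag{3.5}$$

Consider
$$R:=a_s+va_z+(\bar va)_{\bar z}=\Phi^{-1}(Z\Phi^{-1})_{\bar z}\,\Phi-v_{\bar z}c .$$
The first expression shows that $R$ is holomorphic in the disc. The second shows that on the circle
$$|R|\le C\big(|dZ|+|Z||d\Phi|+|\nabla X||d\Phi|\big).$$
The flatness relation $c_{\bar z}+[a,c]=a_z$ gives
$$\operatorname{tr}(a_zc)=\tfrac12(\operatorname{tr}c^2)_{\bar z},\qquad\operatorname{tr}(ac_{\bar z})=\operatorname{tr}(aa_z).$$
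Integrating by parts, we get
$$\int\operatorname{tr}(a_sc)=\int\operatorname{tr}(Rc)+\frac12\int v_{\bar z}\operatorname{tr}c^2+\int\bar v\operatorname{tr}(aa_z).$$

The last term is holomorphic in the disc and does not contribute to (3.5). Since $k\ge2$ and $R$ is holomorphic, we may replace $c$ by $c-c_0-c_1\lambda^{-1}$ in the first term. For the middle term,
$$\big|[\operatorname{tr}c^2]_k\big|\le\mathfrak q+C\,\mathfrak a\max_{|\lambda|=1}|d\Phi| .$$
This proves (3.4). ∎

## 4. Analytic aspects: the Łojasiewicz inequality

We first prove an inequality on the model. It is uniform up to the boundary of $\mathcal Y$.

**Proposition 4.1.** *For each $k\ge2$ there are $\sigma_0>0$, $\varepsilon\in(0,1)$ and $C$ such that every $\eta\in\mathcal Y$ with $|p_k(\eta)|<\sigma_0$ satisfies*
$$|p_k(\eta)|^{1-\varepsilon}\le C\,\mathfrak d(\eta).$$

*Proof.* The values of $|p_k|$ form a semialgebraic subset of $\mathbb R$. If this set misses some interval $(0,\sigma_0)$, there is nothing to prove. Otherwise it contains such an interval, and we put
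$$\psi(\sigma)=\inf\{\mathfrak d(\eta):|p_k(\eta)|=\sigma\}.$$
We must show that $\psi(\sigma)\ge C^{-1}\sigma^{1-\varepsilon}$ for small $\sigma$. Choose a semialgebraic curve $\eta(\sigma)$ with $|p_k|=\sigma$ and $\mathfrak d\le\psi(\sigma)+\sigma$. Constants may depend on this curve.

**Step 1: the roots.** Discard those $P_I$ that vanish identically for small $\sigma$. The roots of the others converge in $S^2$ as $\sigma\to0$. Let $\Gamma$ be the finite set of their limits, and rotate $S^2$ so that $\infty\notin\Gamma$.

By Puiseux's theorem, after substituting $\sigma=s^N$ for a suitable integer $N$, we have
$$P_I(s,z)=\kappa_I(s)\prod_{j=1}^d\big(z-z_{Ij}(s)\big),$$
where $\kappa_I$, $z_{Ij}$ and $\mu$ are analytic at $s=0$. By our normalization, $\kappa_{I_0}(0)\ne0$ for some $I_0$.

Relabel all the roots as $z_i(s)$. A function $f$ that is analytic at $0$ satisfies $|f'|\le C|f|/s$ for small $s>0$. Therefore
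$$|\kappa_I'|\le\frac Cs|\kappa_I|,\qquad|z_i'-z_j'|\le\frac Cs|z_i-z_j|,\qquad|z_i'|\le L \tag{4.1}$$
for some constant $L>0$.

**Step 2: a vector field that follows the roots.** Let $\Gamma_t$ be the $t$-neighbourhood of $\Gamma$. Fix a small $s$. Set $v(z_i(s))=z_i'(s)$, and set $v=0$ outside $\Gamma_{2Ls}$. By (4.1) this function has Lipschitz constant at most $C/s$. Extend it to $\mathbb C$ with the same bound, and let $X$ be the corresponding vector field.

Put $\rho(z)=\min_i|z-z_i(s)|$. Away from the roots,
$$\partial_z\log P_I=\sum_j\frac1{z-z_{Ij}},\qquad(\partial_s+X)\log P_I=\frac{\kappa_I'}{\kappa_I}+\sum_j\frac{v(z)-v(z_{Ij})}{z-z_{Ij}} .$$
The first expression is $O(1/\rho)$. The second is $O(1/s)$, and its gradient is $O(1/(s\rho))$ almost everywhere.

At a given point, use the affine coordinates $P_I/P_{I_1}$, where $P_{I_1}$ has the largest modulus. These coordinates are bounded by one, and $\Pi$ is a fixed smooth function of them. By (3.1) we conclude that, on $\Gamma_1$,
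$$|d\Phi|\le\frac C\rho,\qquad|Z|\le\frac Cs,\qquad|dZ|\le\frac C{s\rho}. \tag{4.2}$$

**Step 3: away from the roots.** Let $t=s^{1/(2d+1)}$, which exceeds $2Ls$ for small $s$. Outside $\Gamma_t$ we have $X=0$. There also $|P|\ge|P_{I_0}|\ge C^{-1}t^d$, where near $\infty$ we use the coordinate $1/z$. The derivatives of $P$ in $(s,z)$ are bounded. Hence
$$|dZ|+|Z||d\Phi|\le Ct^{-2d}=\frac{Ct}s\qquad\text{outside }\Gamma_t. \tag{4.3}$$

**Step 4: conclusion.** We have
$$\|1/\rho\|_{L^{3/2}(\Gamma_t)}\le Ct^{1/3},\qquad s\|\nabla X\|_5\le Cs^{2/5}.$$
Insert (4.2) and (4.3) into (3.4), and use Hölder's inequality and (3.3). This gives
$$Ns^N\le s\Big|\frac{dp_k}{ds}\Big|\le C\big(t^{1/3}\|\mathfrak a\|_3+s^{2/5}\|\mathfrak q\|_{5/4}\big)\le Ct^{1/3}\big(\psi(s^N)+s^N\big).$$
For small $s$ the last summand can be absorbed on the left. So $\psi(\sigma)\ge C^{-1}\sigma^{1-\varepsilon}$ with $\varepsilon=1/(3N(2d+1))$. ∎

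**Theorem 4.2.** *For all $m$ and $\Lambda$ there are $C$ and $\alpha\in(1,\frac32]$ such that every smooth $g:S^2\to U(m)$ with $E(g)\le\Lambda$ satisfies*
$$\operatorname{dist}\big(E(g),8\pi\mathbb Z\big)\le C\|\tau(g)\|_2^\alpha .$$

*Proof.* We may assume that $\delta=\|\tau(g)\|_2$ is small. If $n=0$, the claim is (2.5).

Otherwise let $\eta$ be given by Proposition 3.1. Then $\mathfrak d(\eta)\le C\delta$ by (3.3), and $|p_{2k}|\le C\delta$ by Proposition 2.3. Only finitely many sets $\mathcal Y$ and indices $k\le n$ can occur. So for small $\delta$, Proposition 4.1 gives
$$|p_{2k}|\le C\delta^{1/(1-\varepsilon)},\qquad1\le k\le n,$$
with $C$ and $\varepsilon$ depending only on $m$ and $\Lambda$. Now apply (2.5). ∎

To pass to other targets we use the energy identity of Ding–Tian [DT]. Let $N$ be closed, and let $u_i:S^2\to N$ have bounded energy and $\|\tau(u_i)\|_2\to0$. Then a subsequence converges weakly to a harmonic map $u_\infty$, and the energy densities converge as measures:
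$$\tfrac12|du_i|^2\,d\mathrm{vol}\ \rightharpoonup\ \tfrac12|du_\infty|^2\,d\mathrm{vol}+\sum_{j=1}^Jm_j\delta_{x_j},\qquad m_j\in\mathcal E(N)\setminus\{0\}. \tag{4.4}$$

**Theorem 4.3 (Łojasiewicz–Simon inequality).** *Let $N$ be a closed locally symmetric Riemannian manifold. Then $\mathcal E(N)$ is closed and discrete. For every $\Lambda$ there are $C$ and $\alpha\in(1,\frac32]$ such that every smooth $u:S^2\to N$ with $E(u)\le\Lambda$ satisfies*
$$\operatorname{dist}\big(E(u),\mathcal E(N)\big)\le C\|\tau(u)\|_2^\alpha .$$
*This holds for any Riemannian metric on $S^2$, with $C$ depending on it.*

*Proof.* A conformal change of metric preserves $E$ and changes $\|\tau\|_2$ by a bounded factor. So we may use the round metric. We may also assume that $\delta=\|\tau(u)\|_2$ is small.

Lift $u$ to the universal cover $N_0\times N_1\times\dots\times N_l$. Here $N_0$ has nonpositive curvature, and the other factors are irreducible symmetric spaces of compact type. Both $E$ and $\|\tau\|_2^2$ are sums over the components $u_0,\dots,u_l$.

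The Bochner formula on $S^2$ gives $2E(u_0)\le\|\tau(u_0)\|_2^2$.

For $i\ge1$, let $\mathfrak g_i$ be the Lie algebra of the isometry group of $N_i$, and let $s_x$ be the geodesic symmetry at $x$. The Cartan map
$$x\mapsto\operatorname{Ad}(s_x)\in O(\mathfrak g_i)\subset U(\dim\mathfrak g_i)$$
is a totally geodesic immersion. By irreducibility it multiplies the metric by a constant $k_i>0$. Composition with it therefore multiplies both $E$ and $\|\tau\|_2^2$ by $k_i$. Theorem 4.2 now gives
$$\operatorname{dist}(E(u),\mathcal D)\le C\delta^\alpha,\qquad\mathcal D=\Big\{\sum_{i=1}^l8\pi n_i/k_i:\ n_i\in\mathbb Z_{\ge0}\Big\}.$$

The set $\mathcal D$ is locally finite and closed under addition. The case $\delta=0$ shows that $\mathcal E(N)\subset\mathcal D$. By (4.4), no point of $\mathcal D\setminus\mathcal E(N)$ is a limit of energies of maps whose tension tends to zero in $L^2$. Hence, for small $\delta$, the point of $\mathcal D$ nearest to $E(u)$ belongs to $\mathcal E(N)$. ∎

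For the unit sphere $N=S^n$ one has $\mathcal E(N)\subset4\pi\mathbb Z$ [B]. So for every $n$ and all maps of energy at most $\Lambda$,
$$\operatorname{dist}\big(E(u),4\pi\mathbb Z\big)\le C\|\tau(u)\|_2^\alpha .$$

We finally turn to the flow $\partial_tu=\tau(u)$. Struwe [St] constructed a global weak solution for all initial data of finite energy, and it is smooth after a finite time. He also proved an $\varepsilon$-regularity theorem: if the energy on a ball stays below a constant $\varepsilon_0>0$ for all large times, then all derivatives stay bounded on smaller balls.

**Theorem 4.4 (Polynomial convergence).** *Let $N$ be closed and locally symmetric, and let $u(t):S^2\to N$ be Struwe's solution with arbitrary initial data of finite energy. Then there are a harmonic map $u_\infty$, points $x_1,\dots,x_J$, masses $m_j\in\mathcal E(N)\setminus\{0\}$ and an exponent $\omega>0$ such that, for all large $t$,*
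$$\|u(t)-u_\infty\|_{L^2}\le Ct^{-\omega} \tag{4.5}$$
*and, for all $\varphi\in C^1(S^2)$,*
$$\Big|\frac12\int\varphi\,\big(|du(t)|^2-|du_\infty|^2\big)-\sum_jm_j\varphi(x_j)\Big|\le C\|\varphi\|_{C^1}\,t^{-\omega}. \tag{4.6}$$
*On compact subsets of $S^2\setminus\{x_1,\dots,x_J\}$, $u(t)$ converges to $u_\infty$ at a polynomial rate in every $C^k$-norm.*

*Proof.* Put $\delta(t)=\|\tau(u(t))\|_2$. For large $t$ we have $\frac d{dt}E(u(t))=-\delta^2$. So the energy decreases to a limit $E_\infty$, and $\delta(t_i)\to0$ along some sequence $t_i\to\infty$. After passing to a subsequence, (4.4) holds for $u(t_i)$. This defines $u_\infty$, $x_j$ and $m_j$, and shows that $E_\infty\in\mathcal E(N)$.

Let $f=E(u(t))-E_\infty$. If $f$ vanishes at some large time, the flow is stationary from then on, and we are done. Otherwise, since $\mathcal E(N)$ is discrete, Theorem 4.3 gives $0<f\le C\delta^\alpha$ for large $t$. Consequently
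$$f'\le-C^{-1}f^{2/\alpha},\qquad\delta\le-C\big(f^{1-1/\alpha}\big)'.$$
Integrating these inequalities gives
$$f(t)\le Ct^{-\alpha/(2-\alpha)},\qquad\int_t^\infty\delta\le Ct^{-\omega},\qquad\omega=\frac{\alpha-1}{2-\alpha}.$$
The second estimate proves (4.5).

Next,
$$\Big|\frac d{dt}\,\frac12\int\varphi|du|^2\Big|=\Big|\int\varphi|\tau(u)|^2+\int\langle\tau(u),du(\nabla\varphi)\rangle\Big|\le C\|\varphi\|_{C^1}(\delta^2+\delta).$$
Integrating from $t$ to $t_i$ and letting $i\to\infty$ proves (4.6).

By (4.6), every point other than the $x_j$ has a neighbourhood on which the energy is below $\varepsilon_0$ for all large $t$. All derivatives are then locally bounded away from the $x_j$. Interpolation with (4.5) gives the last assertion. ∎

**Remark 4.5.** Applying (4.6) to cut-off functions shows that the energy of $u(t)$ in the ball of radius $t^{-\omega/3}$ about $x_j$ is $m_j+O(t^{-2\omega/3})$. Thus the bubbles also shrink and approach their final positions at a polynomial rate.

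**Remark 4.6.** The exponent $\alpha$ comes from Puiseux expansions and is not explicit. The genus of the domain is used in an essential way, starting with Lemma 2.1, and we make no claim for surfaces of higher genus.

## References

[A] M. F. Atiyah, *Instantons in two and four dimensions*, Comm. Math. Phys. 93 (1984).

[B] J. L. M. Barbosa, *On minimal immersions of $S^2$ into $S^{2m}$*, Trans. Amer. Math. Soc. 210 (1975).

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[CJLW] Q. Chen, J. Jost, J. Li, G. Wang, *Dirac-harmonic maps*, Math. Z. 254 (2006).

[DT] W. Ding, G. Tian, *Energy identity for a class of approximate harmonic maps from surfaces*, Comm. Anal. Geom. 3 (1995).

[GS] I. Gohberg, E. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sb. 13 (1971).

[K] K. Kurdyka, *On gradients of functions definable in o-minimal structures*, Ann. Inst. Fourier 48 (1998).

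[L] P. D. Lax, *Translation invariant spaces*, Acta Math. 101 (1959).

[LW] L. Lemaire, J. C. Wood, *Jacobi fields along harmonic 2-spheres in 3- and 4-spheres are not all integrable*, Tohoku Math. J. 61 (2009).

[M] T. Mostowski, *Lipschitz equisingularity*, Dissertationes Math. 243 (1985).

[MRS] A. Malchiodi, M. Rupflin, B. Sharp, *Łojasiewicz inequalities near simple bubble trees*, arXiv:2007.07017.

[Q] D. Quillen, *Determinants of Cauchy–Riemann operators over a Riemann surface*, Funct. Anal. Appl. 19 (1985).

[R1] M. Rupflin, *Łojasiewicz inequalities for almost harmonic maps near simple bubble trees*, arXiv:2101.05527.

[R2] M. Rupflin, *Low energy levels of harmonic maps into analytic manifolds*, arXiv:2303.00389.

[RWW] M. Rupflin, A. Waldron, S. Woodward, *Topping's conjecture for solutions of harmonic map flow with isolated bubbles*, arXiv:2610.13746.

[Se] G. Segal, *Loop groups and harmonic maps*, in: Advances in Homotopy Theory, London Math. Soc. Lecture Note Ser. 139 (1989).

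[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[St] M. Struwe, *On the evolution of harmonic mappings of Riemannian surfaces*, Comment. Math. Helv. 60 (1985).

[T1] P. Topping, *Rigidity in the harmonic map heat flow*, J. Differential Geom. 45 (1997).

[T2] P. Topping, *Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow*, Ann. of Math. 159 (2004).

[U] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989).

[V] G. Valli, *On the energy spectrum of harmonic 2-spheres in unitary groups*, Topology 27 (1988).

[W1] A. Waldron, *Łojasiewicz inequalities for maps of the 2-sphere*, arXiv:2312.16686.

[W2] A. Waldron, *Weighted Łojasiewicz inequalities and regularity of harmonic map flow*, arXiv:2504.07054.
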